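# The smoothed number of Pareto optima has exponent 2d

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a problem with $n$ binary variables, one arbitrary objective, and $d$ linear objectives whose coefficients are independent and have densities bounded by $\phi$. For $d\ge2$, the exponent of $n$ in the largest possible expected number of Pareto optima was only known to lie between $d$ and $2d$. We show that it is $2d$. The expected number is at most $(22n^2\phi)^d$ for all densities, and it can be $\Omega((n^2\phi/\log n)^d)$. The upper bound extends to all moments, to integer variables, and to zero-preserving perturbations. For zero-preserving perturbations it lowers the exponent of $n$ from $d^3+d^2+d$ to $2d$ and is tight up to a constant factor. We also determine the average case: $d+1$ linear objectives on $\{0,1\}^n$ with coefficients uniform on $[-1,1]$ have $\Theta((n^2/\log n)^d)$ Pareto optima in expectation.

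## 1. Introduction

### The model

We use the model of Brunsch and Röglin [4]. An adversary chooses a set $S\subseteq\{0,\dots,K\}^n$ and an arbitrary function $V^{d+1}:S\to\mathbb R$. For each $t\in[d]$ and $i\in[n]$, the adversary also chooses a density $[-1,1]\to[0,\phi]$, so $\phi\ge1/2$. The coefficients $V^t_i$ are drawn independently from these densities and define objectives $V^tx=\sum_iV^t_ix_i$. This is the *standard model*. In the *zero-preserving model*, the adversary may also fix any set of coefficients to $0$.

All $d+1$ objectives are minimized. A solution is *Pareto-optimal* if no other solution is at least as good in every objective and better in one. Let $N$ be the number of Pareto-optimal solutions, where solutions with the same objective vector are counted once.

For $K=1$, let $\mathcal N_d(n,\phi)$ and $\mathcal N^0_d(n,\phi)$ be the suprema of $\mathbb EN$ in the standard and zero-preserving models. Constants in asymptotic notation may depend on $d$.

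### Previous results

The bounds below are for $K=1$. See [12] for a survey.

* **Two objectives.** Following Beier and Vöcking [2], the order $\Theta(n^2\phi)$ for $d=1$ was established in [1, 5].
* **Upper bounds.** Röglin and Teng [13] gave the first polynomial bound for every $d$. Moitra and O'Donnell [11] proved $O(n^{2d}\phi^{d(d+1)/2})$. Brunsch and Röglin [4] proved $O(n^{2d}\phi^d)$ for quasiconcave densities. They bounded the $c$-th moment by $O((n^{2d}\phi^d)^c)$ for quasiconcave densities and by $O((n^{2d}\phi^{d(d+1)})^c)$ in general.
* **Zero-preserving perturbations.** The bounds of [4] are $O(n^{d^3+d^2+d}\phi^d)$ for quasiconcave densities and $O((n\phi)^{d^3+d^2+d})$ in general.
* **Lower bounds.** Brunsch, Goyal, Rademacher and Röglin [5] (see also [8]) proved $\Omega(n^{d-1.5}\phi^d)$, up to the point where this becomes exponential in $n$. They also proved $\Omega(n^d)$ for $d+1$ objectives with symmetrically distributed coefficients on $S=\{0,1\}^n$.

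Brunsch and Röglin [4] close with three problems: find tight bounds, decide whether zero-preserving perturbations allow larger Pareto sets or admit a better upper bound, and bound the higher moments under such perturbations.

### New results

**Theorem 1 (upper bound).** In the zero-preserving model, and hence in the standard model, for arbitrary densities and all positive integers $n,d,K,c$,
$$\mathbb E N^c\le e^d\Big(8K\big((K+1)^c-1\big)\,n^2\phi\Big)^{cd}.$$
In particular, $\mathbb EN\le(22K^2n^2\phi)^d$.

The factor $K^{2d}$ replaces the factors $K^{2(d+1)^2}$ and $K^{(d+1)^5}$ that [4] obtains in the two models. Markov's inequality gives, for every integer $c\geq1$,
$$\Pr\big[N\ge (K+1)^{2cd}(22Kn^2\phi)^d\big]\le (K+1)^{-c^2d}.$$

For an interval $J$, the *random instance over $J$* has $S=\{0,1\}^n$, weight vectors $v_1,\dots,v_n\in J^d$, and profits $p_1,\dots,p_n\in J$, all independent and uniform. The objectives are the $d$ coordinates of $Vx=\sum_i x_iv_i$, together with $-p\cdot x$. For $J=[0,1]$ this is the classical random $d$-dimensional knapsack instance.

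**Theorem 2 (average case).** Fix $d\ge1$.

(a) The random instances over $[0,1]$ and over $[-1,1]$ satisfy $\mathbb EN=\Omega((n^2/\log n)^d)$.

(b) The random instance over $[-1,1]$ satisfies $\mathbb EN=\Theta((n^2/\log n)^d)$.

**Theorem 3 (smoothed case).** Fix $d\ge1$. For all sufficiently large $n$ and all $1\le\phi\le2^{\lfloor n/(2d+1)\rfloor}$,
$$\Omega\!\left(\frac{n^{2d}\phi^d}{\log^d n}\right)\le\mathcal N_d(n,\phi)\le \mathcal N^0_d(n,\phi)=\Theta\big(n^{2d}\phi^d\big).$$

An exponential restriction on $\phi$ is necessary because $N\le2^n$. Theorem 3 determines both exponents in both models. It also shows that preserving zeros gains the adversary at most a factor $O(\log^dn)$. In the standard model with $d\ge2$, we do not close this logarithmic gap.

### Methods

The proof of Theorem 1 does not use the witness procedures of [4, 11]. We move every coefficient slightly in favor of a given Pareto optimum, so that it wins by a margin, and then use a packing argument. Moving weights in favor of the winner is the idea of Ta-Shma's proof of the Isolation Lemma [14]. We make the move in quantile coordinates, which handles arbitrary densities.

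The proof of Theorem 2 studies items of small reduced cost, as in the analysis of random integer programs [3, 6, 7]. The lower bound of [5, 8] counts vertices of the convex hull of the objective vectors. We show that a typical vertex, in a suitable range of directions, is surrounded by nearly $n^d$ further Pareto optima. Lemma 8 adapts Lueker's volume-growth argument for random subset sums [10]. Lemma 6 is a variant of the cloning technique of [5].

## 2. Proof of Theorem 1

**Records.** Fix a total order $\prec$ on $S$ along which $V^{d+1}$ is nondecreasing. Call $x$ a *record* for $V$ if for every $y\prec x$ there is $t\in[d]$ with $V^ty>V^tx$. The first solution that attains a given Pareto-optimal objective vector is a record. So $N$ is at most the number of records.

**Quantile coordinates.** Let $P\subseteq[d]\times[n]$ be the set of positions of the random coefficients. For $(t,i)\in P$, let $F_{ti}$ be the distribution function of $V^t_i$, and set
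$$Q_{ti}(u)=\min\{v\in[-1,1]:F_{ti}(v)\ge u\}\qquad(0\le u\le1).$$
Extend $Q_{ti}$ to $\mathbb R$ linearly, with slope $1/\phi$ on each side. Since $F_{ti}$ is $\phi$-Lipschitz and $F_{ti}(Q_{ti}(u))=u$ on $[0,1]$,
$$Q_{ti}(u')-Q_{ti}(u)\ge (u'-u)/\phi\qquad\text{for all real }u'\ge u. \tag{1}$$
Also $|Q_{ti}|\le1+1/(n\phi)\le3$ on $[-1/n,1+1/n]$.

For $u\in\mathbb R^P$, let $V(u)$ have entries $Q_{ti}(u_{ti})$ on $P$ and $0$ elsewhere. If $u$ is uniform on $[0,1]^P$, then $V(u)$ has the law of $V$.

**The shift.** Put $B=K+1$ and $\eta=1/(n(B^c-1))$. For a tuple $\mathbf x=(x^1,\dots,x^c)\in S^c$, define $h(\mathbf x)\in[0,1/n]^P$ by
$$h(\mathbf x)_{ti}=\eta\sum_{l=1}^cB^{c-l}x^l_i .$$
For $w\in\mathbb R^P$, let $T(w)$ be the set of tuples $\mathbf x$ all of whose members are records for $V(w+h(\mathbf x))$. Substituting $u=w+h(\mathbf x)$ separately for each tuple gives
$$\mathbb EN^c\le\sum_{\mathbf x\in S^c}\int_{[0,1]^P}\mathbf 1[x^1,\dots,x^c\text{ are records for }V(u)]\,du\le\int_{[-1/n,1]^P}|T(w)|\,dw .$$
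The last domain has volume at most $(1+1/n)^{dn}\le e^d$. The theorem therefore follows by applying the next claim for $j=1,\dots,c$.

**Claim.** Fix $w\in[-1/n,1]^P$, $j\in[c]$, and $x^1,\dots,x^{j-1}$. Let $X$ be the set of $x$ such that $(x^1,\dots,x^{j-1},x)$ extends to a tuple in $T(w)$. Then $|X|\le(8K(B^c-1)n^2\phi)^d$.

*Proof.* Put
$$\beta=\eta B^{c-j},\qquad s=\frac{\eta}{2\phi},\qquad w'_{ti}=w_{ti}+\eta\sum_{l<j}B^{c-l}x^l_i .$$
Define $\Phi:S\to\mathbb R^d$ by
$$\Phi_t(x)=\sum_{i:(t,i)\in P}\ \sum_{a=1}^{x_i}g_{ti}(a),\qquad g_{ti}(a)=Q_{ti}(w'_{ti}+\beta a-\eta/2)\quad(1\le a\le K).$$
We show that $\Phi$ maps $X$ to well-separated points.

Let $x,y\in X$ with $y\prec x$. Choose a tuple in $T(w)$ that extends $(x^1,\dots,x^{j-1},x)$. Then $x$ is a record for the corresponding matrix $V=V(u)$. The members after the $j$-th contribute between $0$ and $\eta K\sum_{l>j}B^{c-l}=\beta-\eta$ to each coordinate of the shift. Hence
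$$w'_{ti}+\beta x_i\le u_{ti}\le w'_{ti}+\beta(x_i+1)-\eta .$$
By (1), we have $g_{ti}(a)\le V^t_i-s$ for $a\le x_i$, and $g_{ti}(a)\ge V^t_i+s$ for $a>x_i$. Summing these inequalities gives, for every $t$,
$$\Phi_t(y)-\Phi_t(x)\ge V^t(y-x)+s\sum_{i:(t,i)\in P}|y_i-x_i| . \tag{2}$$
Since $x$ is a record, some $t$ has $V^t(y-x)>0$. For this $t$, the solutions $x$ and $y$ must differ at some $i$ with $(t,i)\in P$. So (2) gives $\|\Phi(y)-\Phi(x)\|_\infty>s$.

The arguments of $Q_{ti}$ in the definition of $g_{ti}$ lie in $[-1/n,1+1/n]$. Thus every value of $\Phi_t$ is a subsum of one fixed list of at most $nK$ numbers in $[-3,3]$. The image of $\Phi$ therefore lies in a cube of side $3nK$. Divide this cube into $\lceil3nK/s\rceil^d$ cubes of side at most $s$. Each contains the image of at most one element of $X$. Finally,
$$\lceil3nK/s\rceil=\lceil6K(B^c-1)n^2\phi\rceil\le8K(B^c-1)n^2\phi.\qquad\blacksquare$$

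## 3. Proof of Theorem 2(a)

From now on $d$ is fixed, $n$ is large, and $\alpha=1/(4d)$. We use the following estimate here and in Section 5. If $a\ge1$ is constant and $k=O(\log n)$, then for a sufficiently small constant $\varepsilon\in(0,1)$,
$$\sum_{0\le j\le\varepsilon k}\frac{(ak)^j}{j!}\le\Big(\frac a\varepsilon\Big)^{\varepsilon k}\sum_{j\ge0}\frac{(\varepsilon k)^j}{j!}=\Big(\frac{ea}\varepsilon\Big)^{\varepsilon k}\le n^{1/8}. \tag{3}$$

Let $J$ be $[0,1]$ or $[-1,1]$, and let $\ell$ be its length. Almost surely, distinct solutions have distinct profits, so we may simply count solutions.

Let $\Lambda=[\alpha,2\alpha]^d$. For $\lambda\in\Lambda$ and $v\in J^d$ we have $\lambda\cdot v\in\frac12J$. Define the *reduced costs* and the solution $x^\lambda$ by
$$r_i=\lambda\cdot v_i-p_i,\qquad x^\lambda_i=\mathbf 1[r_i<0].$$
Thus $x^\lambda$ minimizes $\lambda\cdot Vx-p\cdot x$. Set
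$$k=\lceil d\log_2n\rceil,\qquad R=\sqrt{80dk},\qquad M=\big\lfloor\gamma\,(n/\sqrt k)^d\big\rfloor,$$
where $\gamma\in(0,1]$ is a small constant chosen below.

**Lemma 4.** For each $\lambda\in\Lambda$, with probability at least $3/4-o(1)$ there are at least $M/2$ Pareto-optimal solutions $x$ with $\|Vx-Vx^\lambda\|_\infty\le R$. The $o(1)$ is uniform in $\lambda$.

*Proof.* For $D\subseteq[n]$, let $x^D$ be $x^\lambda$ with the coordinates in $D$ flipped. Put
$$z_i=\operatorname{sgn}(r_i)v_i,\qquad z(D)=\sum_{i\in D}z_i,\qquad e(D)=\sum_{i\in D}|r_i|.$$
We call $e(D)$ the *excess* of $D$. Then
$$Vx^D=Vx^\lambda+z(D),\qquad \lambda\cdot Vx^D-p\cdot x^D=\lambda\cdot Vx^\lambda-p\cdot x^\lambda+e(D). \tag{4}$$
We show that most of the $M$ sets of smallest excess give Pareto optima. Let
$$\tau=\ell/(2n),\qquad G=2k^2\tau,\qquad u=16k\tau.$$

*Step 1: the distribution of the cheap items.* On $J^d\times[-G,G]$, the density of $(v_i,r_i)$ equals $\ell^{-d-1}$, with one exception. When $J=[0,1]$, it vanishes on the set $\{\lambda\cdot v<r\le G\}$, whose volume is at most $G(G/\alpha)^d$.

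In that case, modify the law of $(v_i,r_i)$ by giving this set density $1$ and removing the same mass proportionally from $\{|r|>G\}$. Keep the relation $p_i=\lambda\cdot v_i-r_i$. The law of the whole instance changes by at most $nG(G/\alpha)^d=o(1)$ in total variation. So we may assume that the density is constant on $J^d\times[-G,G]$.

Call item $i$ *cheap* if $|r_i|\le G$. Now $|r_i|/\tau$ has density $1/n$ on $[0,2k^2]$. Moreover, given $|r_1|,\dots,|r_n|$, the pairs $(\operatorname{sgn}r_i,v_i)$ of the cheap items are independent and uniform on $\{\pm1\}\times J^d$.

*Step 2: conditioning.* Choose $\varepsilon$ so that (3) holds with $a=4$. With probability $1-o(1)$, all subsets have distinct excesses and the following hold.

1. Between $k$ and $3k$ items have $|r_i|\le2k\tau$.
2. At least $12k$ items have $|r_i|\le u$.
3. At most $n^{3/8}$ sets $D$ have $|D|\le\varepsilon k$ and $e(D)\le G$.

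The first two properties follow from Chebyshev's inequality, since the counts are binomial with means $2k$ and $16k$. The third follows from Markov's inequality, since the expected count is
$$\sum_{j\le\varepsilon k}\binom nj\frac{(2k^2/n)^j}{j!}\le\Big(\sum_{j\le\varepsilon k}\frac{(4k)^j}{j!}\Big)^2\le n^{1/4}.$$
Fix values $|r_1|,\dots,|r_n|$ with these properties. All probabilities in the rest of the proof are conditional on these values.

*Step 3: the sets of smallest excess.* A set of excess at most $G$ contains at most $k$ items with $|r_i|>2k\tau$. By property 1, it has at most $4k$ elements. Property 1 also gives at least $2^k\ge M$ sets of excess at most $G$.

Let $\mathcal F$ consist of the $M$ sets of smallest excess, and let $g\le G$ be the largest excess in $\mathcal F$. All members of $\mathcal F$ consist of cheap items.

Let $\nu(h)$ be the number of sets of excess at most $h$. We claim that $\nu(h+u)\ge2\nu(h)$ whenever $h+u\le G$. By property 2, each set counted by $\nu(h)$ can be extended in at least $8k$ ways by an item with $|r_i|\le u$. Each resulting set has at most $4k$ elements, so it arises at most $4k$ times. This proves the claim.

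Consequently $\nu(g-ju)\le2^{-j}M$ for all integers $j\ge0$, and
$$\sum_{D'\in\mathcal F}(g-e(D'))^d\le\sum_{j\ge0}((j+1)u)^d\,2^{-j}M=O(u^dM). \tag{5}$$

*Step 4: domination is unlikely.* Fix $D\in\mathcal F$. If $x^{D'}$ dominates $x^D$, then $z(D)-z(D')\ge0$ coordinatewise, and (4) gives
$$0\le\lambda\cdot(z(D)-z(D'))\le e(D)-e(D').$$
Hence $D'\in\mathcal F\setminus\{D\}$ and
$$z(D)-z(D')\in\big[0,(g-e(D'))/\alpha\big]^d. \tag{6}$$

Let $j=|D\triangle D'|$. Given the signs of the $r_i$, the coordinates of $z(D)-z(D')$ are independent. Each is a sum of $j$ independent variables that are uniform on intervals of length $\ell\ge1$. Such a sum has density $O(j^{-1/2})$. This is clear for $j=1$, and for $j\ge2$ Fourier inversion bounds the density by $\frac1\pi\int_{\mathbb R}|\sin t/t|^j\,dt=O(j^{-1/2})$. So (6) has probability
$$O\big(j^{-d/2}(g-e(D'))^d\big).$$

First consider the sets $D'$ with $j\le\varepsilon k$. By (3), there are at most $n^{1/8}$ choices for $D\setminus D'$. By property 3, there are at most $n^{3/8}$ choices for $D'\setminus D$. These sets contribute total probability $O(n^{1/2}G^d)=o(1)$.

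By (5), the remaining sets contribute $O(k^{-d/2}u^dM)=O(\gamma)$, with an implied constant independent of $\gamma$. Choose $\gamma$ so that this is at most $1/20$.

Finally, the $z_i$ with $i\in D$ are independent and have mean zero. Therefore $\mathbb E\|z(D)\|_2^2\le4kd$ and $\Pr[\|z(D)\|_\infty>R]\le1/20$.

Altogether, the probability that $x^D$ is dominated or that $\|z(D)\|_\infty>R$ is at most $1/8$. By Markov's inequality, with probability at least $3/4$ this happens for at most half of the sets in $\mathcal F$. ∎

The next lemma shows that different multipliers give different Pareto optima.

**Lemma 5.** Let $\lambda,\mu\in\Lambda$ and $\Delta=\|\lambda-\mu\|_\infty>0$. With probability at least $1-e^{-n\Delta/128}$,
$$\|Vx^\lambda-Vx^\mu\|_\infty\ge n\Delta/(128d).$$

*Proof.* Let $\xi=(\mu-\lambda)/\Delta$. If $x^\lambda_i\ne x^\mu_i$, then $x^\lambda_i-x^\mu_i$ has the sign of $\xi\cdot v_i$. Hence
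$$\xi\cdot(Vx^\lambda-Vx^\mu)=\sum_i|\xi\cdot v_i|\,\mathbf 1[x^\lambda_i\ne x^\mu_i].$$
The variable $\xi\cdot v_i$ has density at most $1$, so $|\xi\cdot v_i|\ge1/4$ with probability at least $1/2$. For such a $v_i$, the interval between $\lambda\cdot v_i$ and $\mu\cdot v_i$ lies in $J$ and has length at least $\Delta/4$. It contains $p_i$ with probability at least $\Delta/8$.

Thus the summands are independent and nonnegative, and each is at least $1/4$ with probability at least $\Delta/16$. By the Chernoff bound, the sum is at least $n\Delta/128$ except with probability $e^{-n\Delta/128}$. The lemma follows because $\|\xi\|_1\le d$. ∎

**Proof of Theorem 2(a).** Let $\Gamma\subseteq\Lambda$ be a cubic grid of spacing $\Delta_0=300dR/n$, with
$$|\Gamma|\ge(\alpha/\Delta_0)^d=\Omega\big((n/\sqrt k)^d\big).$$
Call $\lambda\in\Gamma$ *isolated* if $\|Vx^\lambda-Vx^\mu\|_\infty>2R$ for all other $\mu\in\Gamma$. At most $(2j+1)^d$ grid points are at distance $j\Delta_0$ from $\lambda$. By Lemma 5, $\lambda$ fails to be isolated with probability at most
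$$\sum_{j\ge1}(2j+1)^de^{-2jR}=o(1).$$
So with probability at least $1/2$, a given $\lambda$ is isolated and satisfies the conclusion of Lemma 4. The sets of Pareto optima supplied by distinct isolated multipliers are disjoint. Hence
$$\mathbb EN\ge|\Gamma|M/4=\Omega\big((n^2/k)^d\big).\qquad\blacksquare$$

## 4. Proof of Theorem 3

The upper bounds follow from Theorem 1. For the lower bounds we first introduce the factor $\phi^d$.

**Lemma 6.** Consider an instance with $h$ binary variables, a fixed last objective, and $\mathbb EN=N_0$. Suppose each coefficient is either fixed to $0$ or uniform on $[0,1]$. For $1\le\phi\le2^h$, there is an instance with $n_0=(2d+1)h$ binary variables, densities bounded by $\phi$, and
$$\mathbb EN\ge\Big(\frac{\phi}{8d+4}\Big)^dN_0 .$$
No additional coefficient is fixed to $0$.

*Proof.* If $\phi<2$, just add variables that are $0$ in every feasible solution. So let $\phi\ge2$. Let $S_0$ be the given feasible set. Scale the given coefficients by $1/\phi$, which does not change the Pareto set.

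For each $t\in[d]$, add a block of $2h$ variables. In objective $t$, give $h$ of them the *nominal weight* $1/2$, and give the others the nominal weights $2^{-2},\dots,2^{-h-1}$. All other nominal weights, including those of the old variables, are $0$. Each new coefficient is its nominal weight plus an independent variable uniform on $[0,1/\phi]$. All coefficients then lie in $[0,1]$. Each of the first $d$ objective values of a solution exceeds its nominal value by an amount in $[0,n_0/\phi]$.

The nominal subset sums of a block include all multiples of $2^{-h-1}$ in $[0,h/2]$. Since $\phi\le2^h$, there is a multiple $\sigma$ of $2^{-h-1}$ with $n_0/\phi<\sigma\le2n_0/\phi$. Put
$$q=\lfloor h/(2\sigma)\rfloor+1\ge\phi/(8d+4).$$
For each $j\in\{0,\dots,q-1\}^d$, fix an assignment $z(j)$ of the new variables with nominal value $\sigma j$. The feasible solutions are the pairs $(x,z(j))$ with $x\in S_0$. The last objective is $V^{d+1}(x)-H\sum_tj_t$, where $H>\max V^{d+1}-\min V^{d+1}$.

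Suppose $(y,z(j'))$ is at least as good as $(x,z(j))$ in all objectives. Objective $t$ gives $\sigma j'_t\le\sigma j_t+n_0/\phi$, so $j'_t\le j_t$. The last objective gives $\sum_tj'_t\ge\sum_tj_t$. Hence $j'=j$, and $y$ is at least as good as $x$ in all the original objectives. So each original Pareto-optimal vector yields $q^d$ Pareto-optimal vectors, and all of these are distinct. ∎

Let $h=\lfloor n/(2d+1)\rfloor$. After applying Lemma 6, we pad to $n$ variables with variables that are $0$ in every feasible solution.

**The standard model.** Take the random instance over $[0,1]$ with $h$ items. By Theorem 2(a) and averaging, some fixed profit vector gives $N_0=\Omega((h^2/\log h)^d)$. Lemma 6 yields $\mathcal N_d(n,\phi)=\Omega((n^2\phi/\log n)^d)$.

**The zero-preserving model.** We start from the bicriteria example of Beier and Vöcking [2] and include a short analysis. Item $i$ has profit $2^i$ and a weight $v_i$ uniform on $[0,1]$. Let $\mathcal P_j$ be the Pareto set of the first $j$ items.

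Item $j+1$ has more profit than all earlier items together. So $\mathcal P_{j+1}$ consists of two groups:

* the members of $\mathcal P_j$ with item $j+1$ added;
* the members of $\mathcal P_j$ of weight less than $v_{j+1}$.

We claim that, on $[0,1]$, the expected counting measure of the weights in $\mathcal P_j$ is $\delta_0+j\,dw$, where $\delta_0$ is the unit mass at $0$. This holds for $j=0$. If it holds for $j$, then the two groups contribute $(1+jw)\,dw$ and $\delta_0+j(1-w)\,dw$. Their sum proves the claim for $j+1$.

The second group has expected size $1+j/2$. Hence $\mathbb E|\mathcal P_{j+1}|=\mathbb E|\mathcal P_j|+1+j/2$, which gives $\mathbb E|\mathcal P_j|\ge j^2/4$.

Now take $d$ independent copies on disjoint blocks of $\lfloor h/d\rfloor$ variables, padded to $h$ variables. Objective $t$ is the weight in block $t$, and the last objective is minus the total profit.

Let $x$ be Pareto-optimal in every block. Suppose $y\neq x$ is no heavier than $x$ in any block. Then $y$ has strictly less profit in every block where it differs from $x$, so it has less total profit. Thus all such $x$ are Pareto-optimal and have distinct objective vectors. By independence, $N_0\ge(\lfloor h/d\rfloor^2/4)^d$. Lemma 6 yields $\mathcal N^0_d(n,\phi)=\Omega(n^{2d}\phi^d)$. ∎

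## 5. Proof of Theorem 2(b)

Only the upper bound remains. Put $m=d+1$. The objective vector is $Wx$, where $W$ is an $m\times n$ matrix with independent entries uniform on $[-1,1]$. Write $w_i$ for its columns, $W^t$ for its rows, and $|x-y|$ for Hamming distance.

The shift of Section 2 creates a margin proportional to Hamming distance. We gain the logarithm by showing that Pareto optima with nearly equal objective vectors usually differ in $\Omega(\log n)$ coordinates.

### 5.1 Robust solutions

Call $x$ *robust* if
$$\max_tW^t(y-x)\ge\frac{|x-y|}{n+1}\qquad\text{for all }y\in\{0,1\}^n.$$
Robust solutions are Pareto-optimal. Let $X$ be the set of robust solutions.

**Lemma 7.** $\mathbb EN\le e^m\,\mathbb E|X|$.

*Proof.* Fix $x$. The map $W^t_i\mapsto(nW^t_i+1-2x_i)/(n+1)$ sends $[-1,1]^{m\times n}$ injectively into itself. Its Jacobian is $(1+1/n)^{-mn}\ge e^{-m}$. It turns $W^t(y-x)$ into $(nW^t(y-x)+|x-y|)/(n+1)$. So it sends matrices for which $x$ is Pareto-optimal to matrices for which $x$ is robust. Sum over $x$. ∎

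For $a\in\mathbb R^m$, let $\pi(a)=(a_t-a_m)_{t\in[d]}$. If $x,y\in X$, then $W(y-x)$ has a coordinate at least $|x-y|/(n+1)$ and a coordinate at most $-|x-y|/(n+1)$. Since $\max_ta_t-\min_ta_t\le2\|\pi(a)\|_\infty$, we get
$$|x-y|\le(n+1)\|\pi W(y-x)\|_\infty,\qquad\|W(y-x)\|_\infty\le2\|\pi W(y-x)\|_\infty. \tag{7}$$
In particular, the points $\pi Wx\in[-2n,2n]^d$ with $x\in X$ are $1/(n+1)$-separated. Packing gives two bounds that hold for every $W$:
$$|X|=O(n^{2d}),\qquad |\{x\in X:|x-x_0|\le h\}|=O((hn)^d)\quad\text{for all }x_0\in\{0,1\}^n,\ h\ge1. \tag{8}$$

### 5.2 Pareto optima have small excess

Let $\Sigma=\{\theta\in\mathbb R^m:\|\theta\|_\infty=1\}$. Fix a $1/n$-net $\mathcal T\subset\Sigma$ in the $\ell_1$-norm, of size $O(n^d)$.

For each $\theta\in\mathcal T$, fix a coordinate $t$ with $|\theta_t|=1$. A bar over a vector denotes deletion of this coordinate. In analogy with Section 3, put
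$$r_i=\theta\cdot w_i,\qquad x^\theta_i=\mathbf 1[r_i<0],\qquad z_i=\operatorname{sgn}(r_i)w_i,\qquad z(D)=\sum_{i\in D}z_i,$$
$$e_\theta(x)=\theta\cdot W(x-x^\theta)=\sum_{i:\,x_i\ne x^\theta_i}|r_i| .$$
Given $\bar w_i$, the variable $r_i$ is uniform on an interval of length $2$. This interval contains $[-1/2,1/2]$ whenever $\|\bar w_i\|_\infty\le2\alpha$.

In this section $k=\lceil A\log n\rceil$ for a large constant $A$. Let $I_\theta=\{i:1/n<|r_i|\le k/n\}$.

**Lemma 8.** If $A$ is large enough, then with probability $1-O(1/n)$ the following hold for all $\theta\in\mathcal T$.

(i) At most $2k$ items have $|r_i|\le k/n$.

(ii) For every $a\in[-m,m]^d$ there is $D\subseteq I_\theta$ with $\|\bar z(D)-a\|_\infty\le1/n$.

*Proof.* Fix $\theta$. The count in (i) is binomial with mean at most $k$, so (i) fails with probability at most $e^{-k/3}$.

For (ii), let $\zeta_i=\bar z_i$ if $i\in I_\theta$, and $\zeta_i=0$ otherwise. These vectors are independent. For every measurable $E\subseteq[-2\alpha,2\alpha]^d$,
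$$\Pr[\zeta_i\in E]\ge2^{-d}\,\frac{k-1}{n}\operatorname{vol}(E). \tag{9}$$

Put $B=[-\alpha,\alpha]^d$, $q=m/\alpha$, and $\delta=1/(2qn)$. Split the items into $q$ fixed groups of size at least $\lfloor n/q\rfloor$. It suffices to show that, for each group, every point of $B$ is within $2\delta$ of a subset sum of the group's vectors $\zeta_i$. We can then approximate $a/q\in B$ in each group and add the results.

Consider one group. Start with $U=[-\delta,\delta]^d$. For each item $i$ of the group in turn, replace $U$ by
$$U'=U\cup((U+\zeta_i)\cap B).$$
At all times, every point of $U$ is within $\delta$ of a subset sum.

Let $f$ and $f'$ be the fractions of $B$ covered by $U$ and $U'$, so $f\le f'\le2f$. A point $b\in B\setminus U$ enters $U'$ when $\zeta_i\in b-U$, and $b-U\subseteq[-2\alpha,2\alpha]^d$. By (9),
$$\mathbb E[f'-f\mid U]\ge\kappa\,(k/n)f(1-f)$$
for a constant $\kappa>0$ depending only on $d$. Put $\psi=1/f-1$ and $\psi'=1/f'-1$. Since $\psi-\psi'\ge(f'-f)/(2f^2)$,
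$$\mathbb E[\psi'\mid U]\le\Big(1-\frac{\kappa k}{2n}\Big)\psi .$$
Initially $\psi\le\delta^{-d}$. So after the whole group, $\mathbb E\psi\le\delta^{-d}e^{-\kappa k/(4q)}$.

If some point of $B$ is farther than $\delta$ from the final $U$, then $\psi\ge1-f\ge\delta^d$. By Markov's inequality, this has probability at most $\delta^{-2d}e^{-\kappa k/(4q)}$.

For large $A$, both failure probabilities are $O(n^{-d-1})$. Take a union bound over the groups and over $\mathcal T$. ∎

Set $G=4mk^2/n$.

**Lemma 9.** On the event of Lemma 8, for every Pareto-optimal $x$ there is $\theta\in\mathcal T$ with $e_\theta(x)\le G$ and $|x-x^\theta|\le(4m+2)k$.

*Proof.* Let $Z=W[0,1]^n$, and let $\tau\ge0$ be maximal with $b=Wx-\tau\mathbf 1\in Z$. Then $b$ is a boundary point of the convex set $Z$. So it minimizes some linear functional $\theta^*\in\Sigma$ over $Z$. Choose $\theta\in\mathcal T$ with $\|\theta-\theta^*\|_1\le1/n$.

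Let $\xi$ be a vertex of the polytope $\{\xi\in[0,1]^n:W\xi=b\}$. It has at most $m$ fractional coordinates. It also minimizes $\sum_i(\theta^*\cdot w_i)\xi_i$ over $[0,1]^n$. Since $|r_i-\theta^*\cdot w_i|\le1/n$, it follows that
$$\xi_i=x^\theta_i\qquad\text{whenever }|r_i|>1/n. \tag{10}$$

Let $a=W(\xi-\lfloor\xi\rfloor)$. Then $\|a\|_\infty\le m$, and (10) gives $|\theta\cdot a|\le m/n$. Apply Lemma 8(ii) to $\bar a$ to obtain $D\subseteq I_\theta$. Let $y$ be $\lfloor\xi\rfloor$ with the coordinates in $D$ flipped. By (10),
$$Wy-b=z(D)-a.$$
The $d$ retained coordinates of this vector have absolute value at most $1/n$. By Lemma 8(i), its inner product with $\theta$ has absolute value at most $(2k^2+m)/n$. The deleted coordinate of $\theta$ is $\pm1$, so
$$\|Wy-b\|_\infty\le(2k^2+m+d)/n\le3k^2/n .$$
Since $y$ does not dominate $x$, we conclude that $\tau\le3k^2/n$. Using (10) and Lemma 8(i) again,
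$$e_\theta(x)=\tau\,\theta\cdot\mathbf 1+\sum_ir_i(\xi_i-x^\theta_i)\le3mk^2/n+2k/n\le G .$$
Finally, $x$ differs from $x^\theta$ on at most $2k$ items with $|r_i|\le k/n$, and on at most $G/(k/n)=4mk$ other items. ∎

### 5.3 Counting

Choose $\varepsilon$ so that (3) holds for the present $k$ with $a=5m$, and put $L=\lfloor\varepsilon k\rfloor$. Call $x\in X$ *crowded* if some other $y\in X$ satisfies
$$\|\pi W(y-x)\|_\infty\le L/(n+1).$$
By packing in $[-2n,2n]^d$, the number of robust solutions that are not crowded is
$$O((n^2/L)^d)=O((n^2/\log n)^d).$$

It remains to count the crowded solutions. Call $\theta\in\mathcal T$ *bad* if there are a set $D$ with $1\le|D|\le L$ and a choice of signs such that
$$\sum_{i\in D}|r_i|\le3G\qquad\text{and}\qquad\Big\|\sum_{i\in D}\pm\bar w_i\Big\|_\infty\le2L/n .$$

Fix a set $D$ of size $j$ and the signs. The second condition has probability at most $(2L/n)^d$. Given all the $\bar w_i$, the variables $|r_i|$ are independent and have densities at most $1$. So the first condition has conditional probability at most $(3G)^j/j!$. Since $6nG=24mk^2\le(5mk)^2$, estimate (3) gives
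$$\Pr[\theta\text{ is bad}]\le\Big(\frac{2L}n\Big)^d\sum_{j\le L}\binom nj2^j\frac{(3G)^j}{j!}\le\Big(\frac{2L}n\Big)^d\Big(\sum_{j\le L}\frac{(5mk)^j}{j!}\Big)^2\le n^{-1/2}.$$

Suppose the event of Lemma 8 holds. Let $x$ be crowded, with partner $y$, and let $\theta$ be given by Lemma 9 for $x$. By (7), we have $|x-y|\le L$ and $\|W(y-x)\|_\infty\le2L/n$. Hence
$$e_\theta(y)\le G+2mL/n\le2G.$$
Let $D$ be the set on which $x$ and $y$ differ. At each $i\in D$, one of the two solutions differs from $x^\theta$. Therefore $\sum_{i\in D}|r_i|\le e_\theta(x)+e_\theta(y)\le3G$, and $\theta$ is bad.

So on this event, every crowded solution lies within Hamming distance $(4m+2)k$ of $x^\theta$ for some bad $\theta$. By (8), the expected number of crowded solutions is at most
$$O(1/n)\cdot O(n^{2d})+|\mathcal T|\,n^{-1/2}\cdot O((kn)^d)=O(n^{2d-1/2}\log^dn).$$
Thus $\mathbb E|X|=O((n^2/\log n)^d)$, and Lemma 7 completes the proof. ∎

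## 6. The remaining question

For $d\ge2$ and $\phi$ in the range of Theorem 3, the value of $\mathcal N_d(n,\phi)$ is now known up to a factor $O(\log^dn)$. Theorem 2(b) shows that the logarithm is present for uniformly random objectives. For $d=1$, exponentially growing profits remove it. In the zero-preserving model, a product construction removes it for every $d$. We do not know whether an adversary can remove it in the standard model when $d\ge2$.

The polynomial cost of listing the Pareto set is settled either way. For example, the Nemhauser–Ullmann algorithm [9] computes the Pareto set of every prefix of the items. By Theorems 1 and 2(a), on random $d$-dimensional knapsack instances the expected total size of these sets lies between $\Omega(n^{2d+1}/\log^dn)$ and $O(n^{2d+1})$.

## References

[1] R. Beier, H. Röglin, B. Vöcking. The smoothed number of Pareto optimal solutions in bicriteria integer optimization. *IPCO 2007*, 53–67. Journal version with C. Rösner: *Math. Programming* 200 (2023), 319–355.

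[2] R. Beier, B. Vöcking. Random knapsack in expected polynomial time. *J. Comput. Syst. Sci.* 69 (2004), 306–329.

[3] S. Borst, D. Dadush, S. Huiberts, S. Tiwari. On the integrality gap of binary integer programs with Gaussian data. arXiv:2012.08346.

[4] T. Brunsch, H. Röglin. Improved smoothed analysis of multiobjective optimization. *J. ACM* 62 (2015). arXiv:1111.1546.

[5] T. Brunsch, N. Goyal, L. Rademacher, H. Röglin. Lower bounds for the average and smoothed number of Pareto-optima. *Theory of Computing* 10 (2014), 237–256.

[6] M. Dyer, A. Frieze. Probabilistic analysis of the multidimensional knapsack problem. *Math. Oper. Res.* 14 (1989).

[7] A. Goldberg, A. Marchetti-Spaccamela. On finding the exact solution of a zero-one knapsack problem. *STOC 1984*.

[8] N. Goyal, L. Rademacher. Lower bounds for the average and smoothed number of Pareto optima. arXiv:1107.3876.

[9] G. Nemhauser, Z. Ullmann. Discrete dynamic programming and capital allocation. *Management Science* 15 (1969), 494–505.

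[10] G. Lueker. Exponentially small bounds on the expected optimum of the partition and subset sum problems. *Random Structures & Algorithms* 12 (1998).

[11] A. Moitra, R. O'Donnell. Pareto optimal solutions for smoothed analysts. *SIAM J. Comput.* 41 (2012), 1266–1284.

[12] H. Röglin. Smoothed analysis of Pareto curves in multiobjective optimization. arXiv:2010.11064.

[13] H. Röglin, S.-H. Teng. Smoothed analysis of multiobjective optimization. *FOCS 2009*, 681–690.

[14] N. Ta-Shma. A simple proof of the Isolation Lemma. ECCC Report TR15-080, 2015.
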